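# A Short Proof of the Spectral Gap Theorem in $SU(d)$

Claude

*Autonomous unpublished manuscript*

**Abstract:** Bourgain and Gamburd proved that finitely many algebraic elements generating a dense subgroup of $SU(d)$ have a spectral gap. We give a short proof that needs no sum-product or product theorem and no estimate for escape from subgroups. It rests on the study of almost invariant sets of least measure.

## §0. Introduction and Outline

Fix $d\ge2$ and elements $g_1,\dots,g_k$ of $G=SU(d)$. Put $\Sigma=\{g_1^{\pm1},\dots,g_k^{\pm1}\}$ and $\Gamma=\langle\Sigma\rangle$. The Hecke operator
$$zf(x)=\sum_{j=1}^k\big(f(g_jx)+f(g_j^{-1}x)\big)$$
is self-adjoint on $L^2(G)$ and multiplies constants by $2k$. It has a *spectral gap* if the supremum of its eigenvalues on functions of mean zero is less than $2k$. Our purpose is to reprove the main result of [BG2].

**Theorem 1** (Bourgain–Gamburd). *If $g_1,\dots,g_k\in SU(d)$ have algebraic entries and $\Gamma$ is Zariski dense in $SL_d(\mathbb C)$, then $z$ has a spectral gap.*

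The case $d=2$ is in [BG1], and Benoist and de Saxcé [BdS] extended the theorem to all compact simple Lie groups. These proofs share one plan. The Balog–Szemerédi–Gowers theorem turns a failure of $L^2$-flattening into an approximate group. That group is then excluded by means of the discretized ring theorem, which enters [BdS] through the product theorem of [dS]. One must also show that the random walk escapes from proper subgroups. In [BG2] and [BdS] this takes random matrix products over local fields and an effective Nullstellensatz. The ring theorem now has simpler proofs [GKZ], [OSW], and there is a new approach to escape [BB], but these results concern individual steps of the plan.

The proof below uses none of these tools. It has three main points.

(a) If a set $B$ is almost invariant under left translation by $\Sigma$, then so is its intersection with a typical right translate. When $B$ has essentially the least possible measure, these intersections cannot be much smaller than $B$. Hence most of $B$ has small doubling. The resulting approximate group *contains the generators*, which is why subgroups never have to be considered.

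(b) A small set is far from uniform at a positive proportion of all scales. If the set is almost invariant, then at each such scale $r$ *every* element at distance about $r$ from the identity moves it by a definite amount.

(c) Commutators carry the branching of a set of positive dimension to the scales in (b). Each branching then adds a fixed amount of entropy. This replaces the ring theorem.

Besides basic Lie theory and the Peter–Weyl theorem, we quote four classical results: Pinsker's inequality, Schnirelmann's theorem on additive bases, the Tits alternative and Kesten's theorem. Each is stated where it is used.

Several ideas are borrowed. The multiplicity argument in §5 goes back to Sarnak and Xue [SX]. Its use on compact groups and the separation of words in §7 are due to Gamburd, Jakobson and Sarnak [GJS]. Changing scale by commutators is the idea of the Solovay–Kitaev algorithm [DN], and it is prominent in [BG2]. Adding up entropy scale by scale follows Hochman and Shmerkin [HS] and Hochman [Ho]. The choice of an extremal subset in Lemma 4.3 is a standard device, compare [BG2, §8]. Lemma 7.4 is Tao's argument from [Tao, §4]. Point (a) resembles Hamidoune's method of atoms [Ha] and Carlen's use of two independent copies in the logarithmic Sobolev inequality [C].

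There are two parts. Part I (§1–§4) carries out (b) and (c), and involves no arithmetic. Part II (§5–§7) assumes that there is no gap, produces small almost invariant sets, carries out (a), and reaches a contradiction.

To state the result of Part I, write $|A|$ for normalized Haar measure, $A^\delta$ for the closed $\delta$-neighborhood of $A$ in $G$, and $S^{(m)}$ for the $m$-fold product set. Distances are taken in the operator norm. For $|A|>0$ put
$$b(A)=\sum_{s\in\Sigma}\frac{|sA\setminus A|}{|A|}.$$
Throughout, $\delta=2^{-n}$ with $n$ a positive integer.

**Proposition 2.** *Suppose $\Gamma$ is dense in $G$. Given $0<\kappa\le1$ and $\tau>0$, there are $m\in\mathbb Z_+$ and $\varepsilon_0,\gamma>0$ with the following property, for all small enough $\delta$. Let $A,S\subset G$ be compact sets such that*

(0.1) *$|A|>0$, $\;b(A)\le\varepsilon_0$ and $|A^\delta|\le\delta^\tau$;*

(0.2) *$S=S^{-1}\supset\Sigma\cup\{1\}$;*

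(0.3) *for each $r\in[\delta,1]$, the set $S$ contains at least $\kappa r^{-\kappa}$ points at mutual distances greater than $r$.*

*Then $|S^{(m)}A|\ge\delta^{-\gamma}|A|$.*

This is a relative of the product theorem in [dS], and of the theorem of Lindenstrauss and de Saxcé [LdS] that proper dense Borel subgroups of $SU(2)$ have dimension zero. The hypotheses involving $\Sigma$ are what make it easy to prove.

# Part I: Growth of Almost Invariant Sets

In this part we assume the hypotheses of Proposition 2, with $n$ large. All constants, including those implied by $O$, $\lesssim$ and $\sim$, may depend on $d,\Sigma,\kappa,\tau$. They do not depend on $A$, $S$ or $\delta$.

## §1. Notation and Preliminaries

Let $\mathfrak g=\mathfrak{su}(d)$ and $D=d^2-1$. The metric $\|x-y\|$ on $G$ is bi-invariant, and balls of radius $t\le2$ have measure $\sim t^D$. So for $0<\eta<1$, a set of diameter at most $t$ splits into $O(\eta^{-D})$ sets of diameter at most $\eta t$.

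Put $\rho(x)=\|x-1\|$ and $[x,y]=xyx^{-1}y^{-1}$. Then
$$\rho([x,y])=\|(x-1)(y-1)-(y-1)(x-1)\|\le2\rho(x)\rho(y),\tag{1.1}$$
$$\|xgx^{-1}-ygy^{-1}\|=\rho([y^{-1}x,g])\le2\|x-y\|\,\rho(g).\tag{1.2}$$

For a function $f$ on $G$, write $(gf)(x)=f(g^{-1}x)$. For $0<r\le1$, let $P_r$ be the probability density proportional to $e^{-\rho/r}$. Summing over shells of width $r$ gives
$$P_r\sim r^{-D}e^{-\rho/r},\qquad P_{r/2}\lesssim P_r,\qquad\int\rho\,P_r\lesssim r.\tag{1.3}$$
The function $P_r$ is central. By the triangle inequality, for every probability measure $\nu$,
$$\log(P_r*\nu)\ \text{ is }r^{-1}\text{-Lipschitz}.\tag{1.4}$$

The entropy of a bounded probability density $q$ is $H(q)=-\int q\log q$. By Jensen's inequality,
$$H(q)\le\log|E|\quad\text{if $q$ vanishes off $E$}.\tag{1.5}$$
Pinsker's inequality [CT] says that $\int q\log(q/q')\ge\frac12\|q-q'\|_1^2$ for probability densities $q,q'$. Applying it with $q=q_0,q_1$ and $q'=\frac12(q_0+q_1)$, we get
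$$H\Big(\frac{q_0+q_1}2\Big)\ge\frac{H(q_0)+H(q_1)}2+\frac18\|q_0-q_1\|_1^2.\tag{1.6}$$

Density of $\Gamma$ enters Part I only through the next lemma.

**Lemma 1.7.** (i) *There are a finite set $F\subset\Gamma$ and $0<c_0\le\frac12$ such that*
$$\max_{h\in F}\rho([x,hyh^{-1}])\ge c_0\,\rho(x)\rho(y)\qquad\text{whenever }\rho(x),\rho(y)\le c_0.$$

(ii) *For each $\eta>0$ there are a finite set $F'\subset\Gamma$, an integer $M$ and $c_1>0$ with the following property. If $0<\rho(x)\le c_1$ and $\rho(y)\le\rho(x)/\eta$, then $y$ lies within $\eta\rho(x)$ of a product of at most $M$ elements $hx^{\pm1}h^{-1}$ with $h\in F'$.*

**Proof.** Let $0\ne X\in\mathfrak g$, and let $\Lambda$ be the closed additive group generated by the $hXh^{-1}$, $h\in\Gamma$. It is invariant under conjugation by $G$. It is not discrete, since the $G$-orbit of $X$ is connected and is not a point. Its identity component is therefore a nonzero invariant subspace. As $\mathfrak g$ is simple, $\Lambda=\mathfrak g$.

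Note also that any $x\ne1$ near the identity has the form $1+tX+O(t^2)$, where $t=\rho(x)$ and $X\in\mathfrak g$ has norm one.

(i) Let $X,Y\in\mathfrak g$ have norm one. The $\Gamma$-conjugates of $Y$ span $\mathfrak g$, so one of them, $Y'=hYh^{-1}$, does not commute with $X$. By compactness of the set of pairs $(X,Y)$, we may take $h$ in a fixed finite set, with $\|XY'-Y'X\|\ge c$ for a fixed $c>0$. If $x=1+sX+O(s^2)$ and $y=1+tY+O(t^2)$, the equality in (1.1) gives
$$\rho([x,hyh^{-1}])\ge st\,\big(c-O(s+t)\big).$$

(ii) Write $x=1+tX+O(t^2)$ and $y=1+tY+O_\eta(t^2)$, with $t=\rho(x)$, $\|X\|=1$ and $\|Y\|\le1/\eta$. Since $\Lambda=\mathfrak g$, some finite sum $Z=\sum\pm h_iXh_i^{-1}$ has $\|Y-Z\|<\eta/2$. By compactness, finitely many choices of the $h_i$ and the signs serve for all pairs $(X,Y)$. The corresponding product of the $h_ix^{\pm1}h_i^{-1}$ equals $1+tZ+O_\eta(t^2)$. For small $t$ this lies within $\eta t$ of $y$. ∎

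## §2. Construction of Elements at All Scales

We use Schnirelmann's theorem [N, Chapter 7]: *if $J\subset\mathbb Z_+$ and $\#(J\cap[1,j])\ge\sigma j$ for all $j\ge1$, where $\sigma>0$, then every positive integer is a sum of at most $q(\sigma)$ elements of $J$.*

**Lemma 2.1.** *There are constants $m_0,j_0\in\mathbb Z_+$ such that for each integer $j\in[j_0,n]$, some $w_j\in S^{(m_0)}$ satisfies $\rho(w_j)\sim2^{-j}$ and $\rho(w_j)\le c_0$.*

**Proof.** Let $J_0$ be the set of integers $j\in[1,n]$ such that two points of $S$ have distance in $(2^{-j},2^{1-j}]$. Let $N_j$ be the least number of sets of diameter at most $2^{-j}$ into which $S$ can be split.

We have $N_0\lesssim1$ and $N_j\lesssim N_{j-1}$. Moreover $N_j=N_{j-1}$ for $j\in[1,n]\setminus J_0$. By (0.3), $N_j\ge\kappa2^{\kappa j}$ for $j\le n$. Hence
$$\#(J_0\cap[1,j])\ge cj-C\qquad(1\le j\le n)$$
with constants $c,C>0$. So Schnirelmann's theorem applies to $J=\{1\}\cup J_0\cup\{n+1,n+2,\dots\}$, with $\sigma$ and $q$ constant.

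Fix an integer $j_*\ge2$ with $2^{1-j_*}\le c_0$, and put $j_0=qj_*+1$. Write a given $j\in[j_0,n]$ as a sum of at most $q$ elements of $J$, and discard the terms below $j_*$. This gives
$$j=j_1+\dots+j_l+O(1),\qquad1\le l\le q,\quad j_i\in J_0,\quad j_i\ge j_*.$$
Choose $x_i\in S^{(2)}$ with $2^{-j_i}<\rho(x_i)\le2^{1-j_i}$. Put $y_1=x_1$ and $y_i=[x_i,h_iy_{i-1}h_i^{-1}]$, where $h_i\in F$ comes from Lemma 1.7(i). Inductively,
$$c_0\,\rho(x_i)\rho(y_{i-1})\le\rho(y_i)\le2\rho(x_i)\rho(y_{i-1})\le c_0.$$
Thus $w_j=y_l$ has the required size. By (0.2), $F$ lies in a bounded product set of $S$, and hence so does $w_j$. ∎

## §3. The Rough Scales

Let $p=1_A/|A|$. For real $f\in L^1(G)$ define
$$\|f\|_{(r)}=\sup\Big\{\int fu:\ u:G\to[-1,1]\text{ is }r^{-1}\text{-Lipschitz}\Big\}.$$
This norm is translation invariant and is at most $\|f\|_1$. The quantity
$$\ell_r(x)=\|xp-p\|_{(r)}$$
measures how much $x$ moves $A$, seen at scale $r$. Directly from the definitions,
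$$\ell_r(xy)\le\ell_r(x)+\ell_r(y),\qquad\ell_r(x^{-1})=\ell_r(x)\le\min\big(2,\rho(x)/r\big),\tag{3.1}$$
$$\ell_r(s)\le2b(A)\qquad(s\in\Sigma).\tag{3.2}$$

**Lemma 3.3.** *There are constants $\beta,L,\theta>0$ and a set $R\subset\{0,\dots,n-1\}$, with $\#R\ge\theta n$, such that the following holds. For each $i\in R$ and $r=2^{-i}$, some $y\in G$ has $\rho(y)\le Lr$ and $\ell_r(y)\ge\beta$.*

**Proof.** Put $p_r=P_r*p=\int P_r(y)\,(yp)\,dy$. We estimate $\int p\log p_\delta$ in two ways.

Let $q$ be the average of $yp$ over the ball $\rho(y)\le\delta$. Then $q$ vanishes off $A^\delta$, and $q\lesssim p_\delta$ by (1.3). By (1.4), (1.5) and (0.1),
$$\int p\log p_\delta\ \ge\ \int q\log p_\delta-1\ \ge\ -H(q)-O(1)\ \ge\ \tau n\log2-O(1).\tag{3.4}$$

Next let $r=2^{-i}$ and $u=p_{r/2}/p_r$. By (1.3) and (1.4), $u\lesssim1$ and $\log u$ is $3r^{-1}$-Lipschitz. Hence $u$ is $O(r^{-1})$-Lipschitz. Since $\log u\le u-1$ and $\int p_ru=1$,
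$$\int p\log u\ \le\ \int(p-p_r)u\ \le\ Ca_i,\qquad\text{where }a_i=\int P_r(y)\,\ell_r(y)\,dy.$$
Sum over $0\le i<n$. The left side telescopes to $\int p\log p_\delta-\int p\log p_1$, and $p_1\lesssim1$. So (3.4) yields $\sum a_i\gtrsim n$.

As $a_i\le2$, there are constants $\beta,\theta>0$ such that $R=\{i:a_i\ge2\beta\}$ has at least $\theta n$ elements. By (1.3) we may choose $L$ so that $P_r$ gives mass at most $\beta/2$ to $\{\rho>Lr\}$. This region contributes at most $\beta$ to $a_i$, and the lemma follows. ∎

Almost invariance lets us pass from one element of size about $r$ to all of them.

**Lemma 3.5.** *For each $C_1\ge1$ there are $c_2,\varepsilon_0,i_0>0$ with the following property. If $b(A)\le\varepsilon_0$, $i\in R$, $i\ge i_0$ and $r=2^{-i}$, then*
$$\ell_r(x)\ge c_2\qquad\text{whenever }\ r/C_1\le\rho(x)\le C_1r.$$

**Proof.** Take $y$ from Lemma 3.3. Apply Lemma 1.7(ii) with $\eta=C_1^{-1}\min(1/L,\beta/2)$, choosing $i_0$ so that $C_1r\le c_1$. Then $y$ lies within $\beta r/2$ of a product of at most $M$ elements $hx^{\pm1}h^{-1}$, where each $h$ is a word of bounded length in $\Sigma$. By (3.1) and (3.2),
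$$\beta\le\ell_r(y)\le\beta/2+M\ell_r(x)+O_{C_1}(b(A)).$$
For small $\varepsilon_0$ this gives $\ell_r(x)\ge\beta/(4M)$. ∎

## §4. Growth of Entropy (Amplification)

Let $\Omega=\{j_0,\dots,n\}\times F$, and put $g_\omega=hw_jh^{-1}$ for $\omega=(j,h)\in\Omega$. Fix a constant $m$ such that $xg_\omega x^{-1}\in S^{(m)}$ for all $x\in S$ and $\omega\in\Omega$. For a finitely supported probability measure $\nu$ on $S$, define
$$p_{\nu,\omega}=\sum_x\nu(x)\,(xg_\omega x^{-1})p,\qquad\Phi(\nu)=\frac1{\#\Omega}\sum_{\omega\in\Omega}\big(H(p_{\nu,\omega})-\log|A|\big).$$
Then $\Phi$ vanishes on point masses, and (1.5) gives
$$\Phi(\nu)\le\log\frac{|S^{(m)}A|}{|A|}.\tag{4.1}$$
It remains to find $\nu$ with $\Phi(\nu)\gtrsim n$. Put $t_0=\delta^{\theta/4}$. We first show that mixing two well separated clusters gains a fixed amount.

**Lemma 4.2.** *There are constants $0<\eta<1$ and $c_3>0$ with the following property. Let $x_0,x_1\in S$ and $t=\|x_0-x_1\|\in[t_0,c_0]$. If $\nu_0$ and $\nu_1$ are supported within distance $\eta t$ of $x_0$ and $x_1$ respectively, then*
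$$\Phi\Big(\frac{\nu_0+\nu_1}2\Big)\ge\frac{\Phi(\nu_0)+\Phi(\nu_1)}2+c_3.$$

**Proof.** Let $a=\lfloor\log_2(1/t)\rfloor$, so that $0\le a\le\theta n/4$. At least $\theta n/3$ elements $i\in R$ satisfy $i\ge\theta n/2$. Fix one, and put $r=2^{-i}$ and $j=i-a$. Then $j_0\le j\le n$ and $t\rho(w_j)\sim r$.

Apply Lemma 1.7(i) to $x_1^{-1}x_0$ and $w_j$. Together with (1.2), it gives $\omega=(j,h)$ such that the points $y_v=x_vg_\omega x_v^{-1}$, $v=0,1$, satisfy
$$r/C_1\le\|y_0-y_1\|\le C_1r.$$
Here $C_1$ depends only on the constants in Lemmas 1.7(i) and 2.1. We now fix $\varepsilon_0$ by Lemma 3.5 for this $C_1$, and obtain
$$\|y_0p-y_1p\|_{(r)}=\ell_r(y_1^{-1}y_0)\ge c_2.$$

For $x$ in the support of $\nu_v$, (1.2) gives $\|xg_\omega x^{-1}-y_v\|\le2\eta t\rho(w_j)\lesssim\eta r$. By (3.1), a small enough constant $\eta$ therefore ensures $\|p_{\nu_v,\omega}-y_vp\|_{(r)}\le c_2/4$. Consequently
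$$\|p_{\nu_0,\omega}-p_{\nu_1,\omega}\|_1\ \ge\ \|p_{\nu_0,\omega}-p_{\nu_1,\omega}\|_{(r)}\ \ge\ c_2/2.$$
Different $i$ give different $\omega$, so this holds for a proportion at least $\theta/(3\#F)$ of $\Omega$. Apply (1.6) for every $\omega\in\Omega$ and average. ∎

By (0.3) and the pigeonhole principle, there is a set $E\subset S$ of diameter at most $c_0$, with mutual distances greater than $t_0$, such that $\#E\gtrsim t_0^{-\kappa}$. For nonempty $U\subset E$ put
$$W(U)=\#U\cdot\Big(\frac{t_0}{\max(t_0,\operatorname{diam}U)}\Big)^{\kappa/2}.$$

**Lemma 4.3.** *There is a constant $c_4>0$ such that every nonempty $U\subset E$ carries a probability measure $\nu$ with $\Phi(\nu)\ge c_4\log W(U)$.*

**Proof.** We use induction on $\#U$. For a singleton both sides vanish. Let $\#U\ge2$ and $\Delta=\operatorname{diam}U>t_0$. We may assume that $W(U')<W(U)$ for every nonempty proper subset $U'$, since otherwise the measure on $U'$ will do. It follows that
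$$\#U'\le2^{-\kappa/2}\,\#U\qquad\text{if }U'\subset U\text{ and }\operatorname{diam}U'\le\Delta/2.\tag{4.4}$$
Indeed, this is clear for a singleton. Otherwise $\operatorname{diam}U'>t_0$, and it follows from $W(U')<W(U)$.

Split $U$ into $O(\eta^{-D})$ pieces of diameter at most $\eta\Delta/4$. Let $U_0$ be the largest piece, and pick $x_0\in U_0$. By (4.4), at least $(1-2^{-\kappa/2})\#U$ points of $U$ are farther than $\Delta/4$ from $x_0$. Let $U_1$ be the largest set of such points lying in a single piece, and pick $x_1\in U_1$.

Then $t=\|x_0-x_1\|$ lies in $[t_0,c_0]$ and exceeds $\Delta/4$. So $U_v$ lies within $\eta t$ of $x_v$ for $v=0,1$. Both sets are proper subsets of $U$, and $\#U_v\ge c_5\#U$ for a constant $0<c_5<1$. Hence $W(U_v)\ge c_5W(U)$.

Let $\nu_v$ be the measure on $U_v$ given by induction. By Lemma 4.2,
$$\Phi\Big(\frac{\nu_0+\nu_1}2\Big)\ge c_4\log W(U)-c_4\log\frac1{c_5}+c_3.$$
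The induction closes with $c_4=c_3/\log(1/c_5)$. ∎

**Proof of Proposition 2.** We have $W(E)\gtrsim t_0^{-\kappa/2}=\delta^{-\kappa\theta/8}$. Lemma 4.3 and (4.1) give the conclusion with $\gamma=c_4\kappa\theta/16$. ∎

# Part II: Almost Invariant Sets in the Unitary Group

We now assume the hypotheses of Theorem 1. The group $\Gamma$ is then dense in $G$. Indeed, its closure is an infinite compact Lie group, whose complexified Lie algebra is a nonzero ideal of $\mathfrak{sl}_d(\mathbb C)$ by Zariski density.

Let
$$T=\frac12+\frac z{4k}.$$
Then $0\le T\le1$, and $Tf=\mu*f$ for a symmetric probability measure $\mu$ with support $\Sigma\cup\{1\}$. We write $\mu^{(l)}$ for its $l$-th convolution power.

## §5. Construction of Small Almost Invariant Sets

For $0<\varepsilon<1$, call a pair $(A,\delta)$ *$\varepsilon$-admissible* if $A$ is compact, $|A|>0$, and
$$\delta\le\varepsilon,\qquad b(A)\le\varepsilon,\qquad|A^\delta|\le\delta^{-\varepsilon}|A|.\tag{5.1}$$
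Let $\alpha(\varepsilon)$ be the supremum of $\log|A|/\log\delta$ over these pairs. Such pairs exist, since we may take $A=G$. The supremum is finite, because (5.1) forces $|A|\gtrsim\delta^{D+1}$. It is nondecreasing in $\varepsilon$, so we may set
$$\alpha=\lim_{\varepsilon\to0}\alpha(\varepsilon).$$

**Proposition 3.** *If $z$ has no spectral gap, then $\alpha\ge\frac12$.*

**Proof.** By the Peter–Weyl theorem, there is a sequence of nontrivial irreducible unitary representations $\pi$ along which $\lambda=\|\pi(\mu)\|\to1$. Each $\lambda$ is less than $1$, since a vector fixed by $\pi(\mu)$ is fixed by $\Gamma$, hence by $G$. There are only finitely many irreducible representations of each dimension, so $N=\dim\pi\to\infty$. Below, $o(1)$ refers to this sequence.

The algebra $\mathfrak g$ has a basis of conjugates of $\operatorname{diag}(i,-i,0,\dots,0)$. By the representation theory of $SU(2)$, each of them acts in $\pi$ with norm less than $N$. Hence $\|\pi(g)-1\|\lesssim N\rho(g)$. Choose $\delta\sim N^{-2}$. Then (1.3) gives $\|\pi(P_\delta)-1\|=o(1)$.

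Consider the probability densities $f_l=T^lP_\delta$ for $0\le l\le l_0$, where $l_0=\lceil(1-\lambda)^{-1/2}\log N\rceil$. By Plancherel's formula, uniformly in this range,
$$\|f_l\|_2^2\ \ge\ N\,\|\pi(\mu)^l\pi(P_\delta)\|^2\ \ge\ \tfrac12N\lambda^{2l_0}=N^{1-o(1)}.\tag{5.2}$$
Also $\|f_0\|_2\lesssim N^D$, $\|f_{l_0}\|_2\ge1$, and $l_0/\log N\to\infty$. So for some $l<l_0$ the function $f=f_l$ satisfies $\|Tf\|_2\ge(1-o(1))\|f\|_2$. Since $T^2\le T$,
$$\frac12\sum_g\mu(g)\|gf-f\|_2^2=\|f\|_2^2-\langle Tf,f\rangle\le\|f\|_2^2-\|Tf\|_2^2=o(\|f\|_2^2).$$
By Cauchy–Schwarz, $\|s(f^2)-f^2\|_1=o(\|f\|_2^2)$ for $s\in\Sigma$.

Now consider the compact sets $A_t=\{f\ge t\}$. We have $t|A_t|\le1$ and $\int_0^\infty|A_t|\,dt=1$. By (1.4), $(A_t)^\delta\subset A_{t/e}$. Choose $t>0$ at random with density $2t|A_t|/\|f\|_2^2$. Fubini's theorem gives
$$\mathbb E\,b(A_t)\le\sum_{s\in\Sigma}\frac{\|s(f^2)-f^2\|_1}{\|f\|_2^2}=o(1),\qquad\mathbb E\,\frac{|(A_t)^\delta|}{|A_t|}\le e^2,\qquad\mathbb E\,|A_t|\le\frac2{\|f\|_2^2}.$$
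With positive probability, none of these three variables exceeds four times its mean. For such $t$, the pair $(A_t,\delta)$ is $o(1)$-admissible, and (5.2) gives $|A_t|\le\delta^{1/2-o(1)}$. ∎

## §6. Sets of Least Measure

**Proposition 4.** *There is a sequence of pairs $(A,\delta)$, with $A$ compact and $|A|>0$, along which*
$$\delta\to0,\qquad b(A)\to0,\qquad|A^\delta|\le\delta^{\alpha-o(1)},\qquad|A^{-1}A|\le\delta^{-o(1)}|A|.$$

**Proof.** Let $\varepsilon\to0$ along a sequence, and choose $\varepsilon$-admissible pairs $(B,\delta)$ with $|B|=\delta^{\alpha+o(1)}$. We shall use the identities
$$\int_G|X\cap Yx^{-1}|\,dx=\int_G|X\cap xY|\,dx=|X|\,|Y|.\tag{6.1}$$

Put $B_x=B\cap Bx^{-1}$. If $a,a'$ are independent uniform points of $B$, then $x=a^{-1}a'$ has density $|B_x|/|B|^2$. Left and right translations commute, and both are isometries. Therefore
$$sB_x\setminus B_x\ \subset\ \big((sB\setminus B)\cap sBx^{-1}\big)\cup\big(sB\cap(sB\setminus B)x^{-1}\big),$$
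$$(B_x)^\delta\subset B^\delta\cap B^\delta x^{-1}.$$
Integrating these inclusions by means of (6.1), we find
$$\mathbb E\,b(B_x)\le2b(B)\le2\varepsilon,\qquad\mathbb E\,\frac{|(B_x)^\delta|}{|B_x|}\le\frac{|B^\delta|^2}{|B|^2}\le\delta^{-2\varepsilon}.$$
By Markov's inequality, with probability $1-o(1)$ we have
$$b(B_x)\le\sqrt\varepsilon,\qquad|(B_x)^\delta|\le\delta^{-2\varepsilon}\log(1/\delta)\,|B_x|.$$
In that event $(B_x,\delta)$ is $\varepsilon'$-admissible, where $\varepsilon'\to0$ does not depend on $x$. By the definition of $\alpha(\varepsilon')$, the point $x$ then lies in
$$Q=\{x\in G:\ |B_x|\ge\delta^{\alpha(\varepsilon')}\}.$$
Since $\alpha(\varepsilon')\to\alpha$, (6.1) gives
$$|Q|\le\delta^{-\alpha(\varepsilon')}|B|^2\le\delta^{-o(1)}|B|.$$

We have shown that $a'\in aQ$ with probability $1-o(1)$. So the compact set
$$A=\{a\in B:\ |B\cap aQ|\ge\tfrac23|B|\}$$
has measure $(1-o(1))|B|$. It follows that $b(A)\to0$. Also $|A^\delta|\le|B^\delta|\le\delta^{\alpha-o(1)}$.

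Finally, for all $a,a'\in A$ we have $|Q\cap a^{-1}a'Q|=|aQ\cap a'Q|\ge|B|/3$. By (6.1),
$$|A^{-1}A|\le3|Q|^2/|B|\le\delta^{-o(1)}|A|.\qquad∎$$

## §7. Proof of Theorem 1

We need two standard facts about $\Gamma$. Let $\Gamma_l$ be the set of its elements of word length at most $l$. First, there is $C_0\ge2$ such that
$$\|w-w'\|>C_0^{-l}\qquad\text{for distinct }w,w'\in\Gamma_l.\tag{7.1}$$
To see this, choose a number field and an integer $q\ge1$ such that the matrices $qs$, $s\in\Sigma$, have entries in its ring of integers. A nonzero entry of $q^l(w-w')$ is an algebraic integer whose conjugates all have modulus at most $C^l$. Their product has modulus at least $1$, which gives (7.1).

Second, there is $c>0$ such that
$$\mu^{(l)}(g)\le e^{-2cl}\qquad\text{for all }g\in\Gamma,\ l\ge0.\tag{7.2}$$
Indeed, the Tits alternative [Ti] says that a subgroup of $GL_d(\mathbb C)$ is virtually solvable or contains a nonabelian free group. Zariski density excludes the first case. Kesten's theorem [K] says that if a countable group contains a nonabelian free group, then convolution by any symmetric probability measure whose support generates it has norm less than $1$ on $\ell^2$. This gives (7.2).

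Suppose now that $z$ has no spectral gap. Take the sequence $(A,\delta)$ of Proposition 4, with $\delta=2^{-n}$. By Proposition 3, $|A^\delta|\le\delta^{1/4}$ far enough along it. Put
$$K=\max\Big(\frac{|A^{-1}A|}{|A|},\ 2\big(1-b(A)\big)^{-n}\Big)=\delta^{-o(1)},$$
$$\varphi(g)=\frac{|gA\cap A|}{|A|},\qquad S=\{g\in G:\ \varphi(g)\ge1/K\}.$$

**Lemma 7.3.** *Far enough along the sequence, $S$ is a compact set satisfying (0.2) and (0.3), with $\kappa$ depending only on $g_1,\dots,g_k$.*

**Proof.** The function $\varphi$ is continuous and symmetric. On $\Sigma\cup\{1\}$ we have $\varphi\ge1-b(A)\ge\frac12\ge1/K$. This gives compactness and (0.2).

Jensen's inequality for the spectral measure of the positive operator $T$ gives
$$\sum_g\mu^{(l)}(g)\varphi(g)=\frac{\langle T^l1_A,1_A\rangle}{|A|}\ge\Big(\frac{\langle T1_A,1_A\rangle}{|A|}\Big)^l\ge\big(1-b(A)\big)^l.$$
The left side is at most $\mu^{(l)}(S)+1/K$. By the choice of $K$, once $b(A)$ is small,
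$$\mu^{(l)}(S)\ge\tfrac12\big(1-b(A)\big)^l\ge\tfrac12e^{-cl}\qquad(0\le l\le n).$$
By (7.2), $\#(S\cap\Gamma_l)\ge\frac12e^{cl}$.

Given $r\in[\delta,1]$, take $l=\lfloor\log(1/r)/\log C_0\rfloor\le n$. By (7.1), the points of $S\cap\Gamma_l$ have mutual distances greater than $r$. Their number is at least $\frac12e^{-c}\,r^{-c/\log C_0}$. This proves (0.3). ∎

**Lemma 7.4.** *For every $m\ge1$, we have $|S^{(m)}A|\le K^{2m+1}|A|$.*

**Proof.** Let $Y$ be compact, and let $x=a^{-1}sy\in A^{-1}SY$. Each $a'\in A\cap s^{-1}A$ gives a factorization
$$x=(a^{-1}sa')\,(a'^{-1}y),\qquad a^{-1}sa'\in A^{-1}A,\quad a'^{-1}y\in A^{-1}Y.$$
Hence $1_{A^{-1}A}*1_{A^{-1}Y}(x)\ge|A\cap s^{-1}A|\ge|A|/K$. Integrating over $x$ and using $|A^{-1}A|\le K|A|$, we get
$$|A^{-1}SY|\le K^2|A^{-1}Y|.$$
By induction, $|S^{(m)}A|\le|A^{-1}S^{(m)}A|\le K^{2m}|A^{-1}A|\le K^{2m+1}|A|$. ∎

Let $m,\varepsilon_0,\gamma$ be given by Proposition 2 for $\tau=\frac14$ and the $\kappa$ of Lemma 7.3. These numbers do not vary along the sequence, and all the hypotheses of Proposition 2 eventually hold. Therefore
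$$\delta^{-\gamma}\ \le\ \frac{|S^{(m)}A|}{|A|}\ \le\ K^{2m+1}=\delta^{-o(1)}.$$
This contradiction proves Theorem 1. ∎

**Remark 1.** The two-sided bound $\|z\|<2k$ on functions of mean zero follows as well. The $4k^2$ products $g_i^{\pm1}g_j^{\pm1}$ generate a subgroup of index at most two in $\Gamma$, which is still Zariski dense. Their Hecke operator is $2z^2$, and Theorem 1 applies to it.

**Remark 2.** Algebraicity was used only to obtain (7.1). The proof therefore gives a spectral gap for every finite set that generates a dense subgroup of $SU(d)$ and satisfies this separation property. For $d=2$ a criterion of this kind is proved in [BG1]. The general criterion of [BdS] asks instead for non-concentration near all proper closed subgroups.
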